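\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\J{{\mathcal J}}
\def\cN{{\mathcal N}}
\def\cC{{\mathcal C}}
\def\ind{\mathrm{ind}\,}
\def\rk{\mathrm{rank}\,}
\def\coker{\mathrm{coker}\,}
\def\mi{\hat\iota}

\begin{document}

\title{The type numbers of closed geodesics in compact space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Katok \cite{Katok} found irreversible Finsler metrics on $S^n$ with only $2[(n+1)/2]$ prime closed geodesics. The conjecture that there are never fewer goes back to Anosov \cite{Anosov74}. Katok's metrics descend to lens spaces and to real projective spaces. One may therefore ask on which compact space forms $M=S^n/\Gamma$, and in which free homotopy classes $[h]$, the number of closed geodesics can be finite, and how small it can be.

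Taimanov \cite{T} studied the rational equivariant cohomology of the spaces of non-contractible curves in $M$. For bumpy metrics he derived the existence of two closed geodesics of class $[h]$ on $\R P^2$, on odd-dimensional space forms under conditions on the centralizer $C(h)$, and on all projective spaces if the metric is reversible. Liu, Long and Xiao \cite{LLX} obtained two closed geodesics for all bumpy metrics and all $h\neq1$. For bumpy spheres the same bound is due to Duan and Long \cite{DL} and to Rademacher \cite{Rad10}. The larger bounds known to us for bumpy metrics assume conditions on the curvature or on the indices \cite{AM,DLW,LQ,LW}.

Recently OpenAI \cite{OAI} proved that every Riemannian sphere, and hence every Riemannian space form, has infinitely many closed geodesics; see also \cite{CDZ}. That proof uses the reversal of curves and does not prescribe a non-trivial homotopy class. Infinitely many non-contractible closed geodesics were found on every Riemannian $\R P^2$ in \cite{LWY}.

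In this article we show that if a class $[h]$ contains finitely many closed geodesics, up to iteration, then their type numbers differ from the equivariant Betti numbers by a constant in all large degrees (Theorem 3). This has the following consequences.

\begin{enumerate}
\item Let $n\geq4$. The class $[h]$ contains infinitely many closed geodesics if the Finsler metric is reversible and $h$ is conjugate to $h^{-1}$, or if the metric is arbitrary and $C(h)$ is not cyclic (Theorem 4). In particular, every Riemannian $\R P^n$, $n\geq4$, has infinitely many non-contractible closed geodesics.

\item A compact space form of any dimension $n\ge2$ carries a Finsler metric with finitely many prime closed geodesics if and only if its fundamental group is cyclic (Theorem 5).

\item Every bumpy Finsler metric on an orientable space form of dimension $n\geq3$ has at least four prime closed geodesics (Theorem 6). This proves Anosov's conjecture for bumpy metrics on $S^3$ and $S^4$.
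\end{enumerate}

The first two results need no assumption on degeneracy, curvature or indices. We do not prove Anosov's conjecture in general, and the first result remains open for $n=3$ and $h\neq1$.

The idea of combining the Smith inequality with a bound on barcodes comes from Shelukhin \cite{Sh} and from \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. For loop spaces it is used in \cite{OAI}, with the prime $2$ and the reflection. We use large odd primes instead, and Theorem 3 needs no symmetry of the metric. Theorem 2 rests on the ideas of \cite{GH,HR}. For Riemannian spheres and coefficients in $\F_2$ a sharper form of it is proved by a cutting construction in \cite{OAI,CDZ}; we give a short proof of the form we need. No result of these two preprints is assumed below.

\section{The path spaces}

Let $M=S^n/\Gamma$, $n\geq3$, where $\Gamma$ acts freely and isometrically, and let $F$ be a Finsler metric on $M$. We denote by $S=\int F$ the length and by $E=\int F^2$ the energy of a curve. For $h\in\Gamma$ let $\Lambda=\Lambda M[h]$ be the space of closed $H^1$-curves of class $[h]$, and put $\Lambda^t=\{E<t^2\}$. We have
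$$
\Lambda=X/C(h),\qquad X=\{\gamma:\R\to S^n \mid \gamma(\tau+1)=h\gamma(\tau)\}.
$$
The circle $\R/|h|\Z$, where $|h|$ is the order of $h$, acts on $X$ by shifts.

A closed geodesic is a non-constant critical $S^1$-orbit of $E$. It is {\it prime} if it is not an iterate. We call the class $[h]$ {\it finite} if all its closed geodesics are iterates of finitely many prime ones. We use the following standard facts; see \cite{Anosov80,Bott,GM} and, for Finsler metrics, \cite{BL,Rad92}.

1) The inclusion $\Lambda^t\subset\{S<t\}$ is a weak homotopy equivalence. For every $k$ the space $\Lambda^t$ is $\Z_k$-homotopy equivalent to a finite-dimensional $\Z_k$-manifold of broken geodesics. Hence the Smith inequality and the localization theorem apply to it.

2) For a prime closed geodesic $c$ with mean index $\mi=\mi(c)$, Bott's formula gives
\begin{equation}
\label{bott}
\ind c^m=m\mi+r(m)+\sum_\theta s_\theta\,\psi(m\theta),\qquad \psi(x)=\{x\}-\tfrac12 .
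\end{equation}
Here $\theta$ runs over finitely many irrational numbers, the $s_\theta$ are integers, and $r$ is periodic. If the metric is bumpy, then $r=0$. The parity of $\ind c^m$ depends only on the parity of $m$.

3) An isolated iterate $c^m$ has a finitely generated integral critical group in a slice, on which $\Z_m$ acts. There is an integer $D$ such that this group, with the action of the generator of $\Z_m$ and with degrees shifted by $\ind c^m$, depends only on $\gcd(m,D)$. Over a field in which $m$ is invertible, the local $S^1$-equivariant cohomology of $c^m$ is the $\Z_m$-invariant part of the slice cohomology. The ordinary local homology over any field has rank at most twice that of the slice homology.

Suppose that $[h]$ is finite. We choose one $D$ for all the prime geodesics involved, divisible by $2|\Gamma|$ and by the periods of the functions $r$. We call $\rho=\mi(c)/S(c)$ the {\it frequency} of $c$ and of its iterates. There is a constant $\kappa$ such that the local groups just mentioned, for a geodesic of length $a$ and frequency $\rho$, vanish in degrees $j$ with $|j-\rho a|>\kappa$.

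The {\it type number} $\mu_j$ is the sum, over all closed geodesics of class $[h]$, of the dimensions of their local rational equivariant cohomology in degree $j$. It is finite and bounded for $j>\kappa$. Put $b_j=\dim H^j_{S^1}(\Lambda,\Lambda_0;\Q)$, where $\Lambda_0$ is the set of one-point curves in $\Lambda$.

We describe the homology of sublevel sets by barcodes. A bar of degree $j$ is the interval of levels during which a class of degree $j$ lives. If $Q_j$ is the number of finite bars of degree $j$ in $H_*^{S^1}(\Lambda^t,\Lambda_0;\Q)$, then the Morse relations read
\begin{equation}
\label{morse}
\mu_j=b_j+Q_j+Q_{j-1}.
\end{equation}

The next lemma is a form of the common index jump theorem \cite{LZ}.

\begin{lemma}
Let $c_i$ be finitely many prime geodesics with $\mi(c_i)>0$, and let $m_0,d_0$ be positive integers. There is a set of multiples $d$ of $d_0$, with bounded gaps, for which there are multiples $k_i$ of $D$ such that $|k_i\mi(c_i)-d|<1$ and
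$$
\ind c_i^{k_i+m}=d+\ind c_i^m,\qquad 1\leq m\leq m_0 .
$$
For a bumpy metric we also have $\ind c_i^{k_i-m}=d-\ind c_i^m$.
\end{lemma}

{\sc Proof.} Take the large $d$ for which all the numbers $d/(D\mi(c_i))$ and $d\theta/\mi(c_i)$ are sufficiently close to integers. This set has bounded gaps. Let $k_i$ be the multiple of $D$ nearest to $d/\mi(c_i)$. By (\ref{bott}), the two sides of each equality are integers which differ by less than $1$. For the second equality we use that $\psi$ is odd. $\square$

\section{Homotopy quotients of the path spaces}

In this section and in \S5 we exclude the contractible class of an even-dimensional projective space. Put
$$
N=\begin{cases} n & \text{if $n$ is odd or $\Gamma=1$,}\\ 2n-1 & \text{if $n$ is even and $h\neq1$,}\end{cases}
\qquad \nu=N-1 .
$$
Let $\J$ be the set of all positive integers if $N$ is odd, and the set of odd positive integers if $N$ is even. For a field $\K$ we write $R=H^*(BS^1;\K)=\K[u]$.

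Let $\K=\F_p$, where $p\equiv1$ modulo $2|\Gamma|$. If $\Z_p\subset S^1$ acts trivially on an $S^1$-space $Y$, there is a natural isomorphism $H^*_{S^1}(Y)=H^*(Y)\otimes R$. Indeed, by the Leray--Hirsch theorem, $H^*_{S^1}(Y)$ is the quotient of $H^*_{\Z_p}(Y)$ by the generator of $H^1(B\Z_p)$. The $p$-th iteration identifies $\Lambda^t$ with the fixed set of $\Z_p$ in $\Lambda^{pt}$. So it induces $R$-linear maps
\begin{equation}
\label{phi}
\Phi:H^*_{S^1}(\Lambda)\to H^*(\Lambda)\otimes R,\qquad
H^*_{S^1}(\Lambda^{pt})\to H^*(\Lambda^t)\otimes R .
\end{equation}
By the localization theorem, the second map becomes an isomorphism when $u$ is inverted.

\begin{theorem}
Let $\K$ be $\Q$, or $\F_p$ with $p\equiv1$ modulo $2|\Gamma|$. Then

1) $H^*(\Lambda)$ has a basis which consists of $1$ and of one class in each of the degrees $j\nu$ and $j\nu+1$, $j\in\J$. We give these classes the weights $0$ and $j$ respectively;

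2) $A=H^*_{S^1}(\Lambda)=R\oplus\bigoplus_{j\in\J}A_j$ as an $R$-module. If $j\neq0$ in $\K$, then $A_j$ is $\K$ placed in degree $j\nu$. Otherwise $A_j$ is free, with generators of degrees $j\nu$ and $j\nu+1$;

3) if $\K=\F_p$ and $k$ is a primitive root modulo $p$, there are graded automorphisms $\Psi$ of $H^*(\Lambda)$ and of the $R$-module $A$ which commute with $\Phi$ and with the map $A\to H^*(\Lambda)$, and such that $\Psi$ multiplies the classes of weight $j$ by $k^j$.
\end{theorem}

{\sc Proof.} First let $\Lambda=\Lambda S^N$. Its homology and its equivariant homology are the Hochschild and the cyclic homology of the free algebra $H_*(\Omega S^N)$ on one generator of degree $\nu$ \cite{Goodwillie}. These split according to the word length $j$. The $j$-th summand of the cyclic homology is $H_{*-j\nu}(\Z_j;\K)$, where the generator of $\Z_j$ acts by $(-1)^{(j-1)\nu}$; see \cite[\S3.1]{Loday} and \cite{CC}. This gives 1) and 2). For 3), take the automorphisms induced by a self-map of $S^N$ of degree $k$.

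It remains to join $\Lambda$ to $\Lambda S^N$ by maps which are equivariant for $\R/|h|\Z$, commute with the $p$-th iteration, and are $\K$-homology equivalences. Replacing a circle by its $|h|$-fold cover does not change equivariant cohomology over $\K$.

The covering $X\to\Lambda$ is such a map, because the elements of $C(h)$ act on $X$ by maps homotopic to the identity. For odd $n$ they lie in the centralizer of $h$ in $SO(n+1)$, which is connected. For even $n$ they act by shifts.

Let $Y$ be a $2$-connected manifold on which $h$ acts by a map homotopic to the identity, and let $X(Y)$ be defined in the same way as $X=X(S^n)$. The inclusion of $X(Y)$ into $\Lambda Y=\mathrm{Map}(\R/|h|\Z,Y)$ is a map of fibrations over $Y$. On the homotopy groups of the fibres it is multiplication by $|h|$. Hence it is a $\K$-homology equivalence. For odd $n$ we take $Y=S^n$, and the proof is complete.

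Let $n$ be even and $h=-1$. Take for $Y$ the unit tangent bundle of $S^n$. The geodesic flow joins $h$ to the identity of $Y$. The fibre of $X(Y)\to X$ is the space of sections of a non-orientable $S^{n-1}$-bundle over the circle. It is simply connected. After $2$ is inverted, its homotopy groups are built from the kernels and cokernels of multiplication by $-2$ on $\pi_*(S^{n-1})$, so they vanish. Finally, a map $Y\to S^{2n-1}$ of degree one is a $\K$-homology equivalence, and it induces one on free loop spaces. The required chain is
$$
\Lambda\leftarrow X\leftarrow X(Y)\to\Lambda Y\to\Lambda S^{2n-1}.\qquad\square
$$

Put $g_j=1$ if $j\in\nu\J$, and $g_j=0$ otherwise. For $h=1$ we have $H^*_{S^1}(\Lambda_0;\Q)=R\oplus R[-n]$, and the torsion of $A$ restricts to zero there. Hence
\begin{equation}
\label{betti}
b_j-g_j=\begin{cases}
1 & \text{if $h\neq1$ and $j\geq0$ is even,}\\
1 & \text{if $h=1$ and $j=n+1,n+3,\dots$,}\\
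0 & \text{otherwise.}
\end{cases}
\end{equation}

{\sc Remark.} For $h\neq1$ these Betti numbers agree with \cite[Theorem 3]{T}. The ring structure stated there needs a correction, since no power of $u$ vanishes. Also, contrary to a statement in \cite{T}, $C(h)$ need not be cyclic: a central element of the quaternion group is an example.

\section{The length filtration}

In this section $\K$ is any field and $h$ is any element of $\Gamma$. Consider graded vector spaces $V_*(t)$, $t\in\R$, with compatible maps $V_*(t)\to V_*(t')$ for $t<t'$ and with direct limit $V_*(\infty)$. We call $V$ {\it $\alpha$-regular} if for every $\varepsilon>0$ there is $C$ such that, for all $j$ and with $\delta=\varepsilon j+C$,

(i) an element of $V_j(t)$ which vanishes in $V_j(\infty)$ vanishes in $V_j(t+\delta)$;

(ii) the map $V_j(t)\to V_j(\infty)$ is onto for $t\geq\alpha j+\delta$ and is zero for $t\leq\alpha j-\delta$.

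\begin{theorem}
There is $\alpha\geq0$, depending only on $F$ and $\K$, such that $H_*(\Lambda^t;\K)$ is $\alpha$-regular for every class $[h]$.
\end{theorem}

{\sc Proof.} We may filter by length. Let $\Omega$ be the space of loops in $S^n$ based at $x_0$, and put $\Omega^t=\{S<t\}$. The Pontryagin ring is $H_*(\Omega)=\K[U]$, with $\deg U=n-1$. Concatenation maps $\Omega^t\times\Omega^{t'}$ to $\Omega^{t+t'}$. We say that an equality holds {\it at level $t$} if it holds in $H_*(\Omega^t)$. We fix a representative of $U$ at a finite level. The letter $c$ denotes constants which depend only on the metric and on this choice.

1) {\it Every reduced class $x\in\widetilde H_j(\Omega^t)$ has the form $yU$ at level $t+c$.}

The space $P^t$ of paths from $x_0$ of length less than $t$ is contractible. So $x$ is the boundary of a class $\xi\in H_{j+1}(P^t,\Omega^t)$. Cover $S^n$ by a small ball $O$ about $x_0$ and a complementary disc $B$, which overlap in a collar. By excision, $\xi$ is represented by paths ending in $B$, modulo paths ending in $B\cap O$. Choose a continuous family of paths $w(z)$ of bounded length from $x_0$ to $z\in B$. Deform each path $\gamma$ ending at $z$ to $(\gamma\, w(z)^{-1})\,w(z)$. Then $\xi$ becomes the image of a class $y\times[B]$ of $\Omega\times(B,B\cap O)$. After the endpoints are retracted from $O$ to $x_0$, its boundary is $\pm yU$. Each step increases lengths by at most a constant.

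2) {\it Cutting of loops} (cf.\ \cite{GH}). Let $B'$ be a closed ball which does not contain $x_0$. If $\gamma(\tau)\in B'$, cut $\gamma$ at $\tau$ and close both parts by a path from $\gamma(\tau)$ to $x_0$, chosen continuously. This defines a map
$$
([0,1]/\partial)\wedge\Omega_+\to(B'/\partial B')\wedge(\Omega\times\Omega)_+ .
$$
If $\Omega\times\Omega$ is filtered by the sum of the lengths, we obtain
$$
\Delta:H_j(\Omega^t)\to H_{j-n+1}((\Omega\times\Omega)^{t+c}).
$$
The junction point of two concatenated loops lies outside $B'$. Dividing $[0,1]$ there, we get
\begin{equation}
\label{der}
\Delta(xy)=\pm\Delta(x)\,y\pm x\,\Delta(y)
\end{equation}
in the homology of $(\Omega\times\Omega)^{t+t'+c}$, where $t$ and $t'$ are the levels of $x$ and $y$. Here $x$ acts on the first factor, $y$ acts on the second, and the signs depend only on the degrees. In the limit $\Delta(U)=\pm1\otimes1$. So $1\otimes U^{k-1}$ has coefficient $\pm1$ in $\Delta(U^k)$.

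3) {\it Division by $U^k$.} Let $f(k)$ be the infimum of the levels at which $U^k$ is represented. This function is subadditive, so $f(k)/(k(n-1))$ has a limit $\alpha$. This proves (ii) for $\Omega$.

Fix $k\geq2$. Put $s=f(k-1)$ and $v=f(k)+1$, and let $V\in H_*(\Omega^v)$ represent $U^k$. The cohomology class $\omega$ dual to $U^{k-1}$ vanishes on $\Omega^s$, so it lifts to $H^*(\Omega,\Omega^s)$. We have
$$
(\Omega\times\Omega)^{t+c}\subset(\Omega^{t+c-s}\times\Omega)\cup(\Omega\times\Omega^s).
$$
By excision, $\Delta$ followed by the slant product with the lift of $\omega$ gives maps
$$
T:H_j(\Omega^t)\to H_{j-k(n-1)}(\Omega^{t+c-s}),
$$
which are compatible with raising the level.

Below $b$ denotes constants which may depend on $k$, but not on $j$ or $t$. Let $y$ have level $t$, and apply (\ref{der}) to $yV$. The class $\omega$ annihilates the first term, for reasons of degree. It takes $\Delta(V)$ to a class of degree $0$ which equals $\pm1$ at some fixed level. Hence $T(yV)=\pm y$ at level $t+b$.

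By 1), every $x\in H_j(\Omega^t)$ with $j\geq k(n-1)$ has the form $yV$ at level $t+b$. Therefore
\begin{equation}
\label{div}
x=\pm(Tx)V\quad\text{at level } t+b .
\end{equation}
Also by 1), a class of level $t$ and of degree less than $k(n-1)$ which vanishes in $H_*(\Omega)$ vanishes at level $t+b$.

4) {\it Proof of (i) for $\Omega$.} Let $x\in H_j(\Omega^t)$ vanish in the limit, and put $l=[j/(k(n-1))]$. The class $x_i=T^ix$ has level $t-i(s-c)$. Note that $v-s+c\leq c_1$, where $c_1=f(1)+1+c$ does not depend on $k$. Apply (\ref{div}) to $x_i$ and multiply by $V^i$. We get
$$
x_iV^i=\pm x_{i+1}V^{i+1}\quad\text{at level } t+ic_1+b,\qquad 0\le i<l .
$$
So $x=\pm x_lV^l$ at level $t+lc_1+b$. The class $x_l$ has degree less than $k(n-1)$, and it vanishes in the limit, since $U$ is not a zero divisor. Hence $x_lV^l$, and so $x$, vanishes at level $t+lc_1+b$. For large $k$ we have $lc_1\leq\varepsilon j$.

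5) {\it Free loops.} Consider a long exact sequence $V'_j\to V_j\to V''_j\to V'_{j-1}$ in which $V'$ and $V$ are $\alpha$-regular. We claim that $V''$ is also $\alpha$-regular. We use one $\delta$ for $V'$ and $V$ in the degrees $j$ and $j-1$.

Let $x\in V''_j(t)$ vanish in the limit. Its image in $V'_{j-1}$ vanishes at level $t+\delta$, so $x$ comes from some $y\in V_j(t+\delta)$. If $y$ vanishes in the limit, then $x$ vanishes at level $t+2\delta$. Otherwise $t+\delta>\alpha j-\delta$. Then the limit of $y$ comes from some $z\in V'_j(t+3\delta)$, and $y-z$ vanishes at level $t+4\delta$. This proves (i).

A class of $V''_j(\infty)$ is represented at a level close to $\alpha j$: represent its image in $V'_{j-1}$, wait until the image of this representative in $V_{j-1}$ vanishes, lift it, and correct the lift by a class from $V_j$. For $t\le\alpha j-3\delta-\alpha$, a class of $V''_j(t)$ comes from $V_j(t+\delta)$ and so vanishes in the limit. This proves (ii).

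Now cover $M$ by finitely many balls which are convex for the round metric. Consider the curves of $\Lambda$ whose initial point lies in a given non-empty convex set. They form a space homotopy equivalent to finitely many copies of $\Omega$, and the maps and homotopies increase lengths by at most a constant. So its filtered homology is $\alpha$-regular. The theorem follows by the Mayer--Vietoris sequence and induction on the number of convex sets. $\square$

\begin{lemma}
Let $[h]$ be finite, and let $H_*(\Lambda;\K)$ be infinite-dimensional. The barcode of $H_*(\Lambda^t;\K)$ has the following properties.

1) The number of finite bars which contain $t$ is bounded.

2) For large $t$, the degree $j$ of such a bar satisfies $|j-\rho t|\leq\kappa+1$ for one of the frequencies $\rho$.

3) The number $\rho_*=1/\alpha$ is one of the frequencies. An infinite bar of large degree $j$ starts at a level $a$ with $|j-\rho_*a|\leq\kappa$.
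\end{lemma}

{\sc Proof.} The ends $a<a'$ of a finite bar of degree $j$ satisfy $|j-\rho a|\leq\kappa$ and $|j+1-\rho'a'|\leq\kappa$ for some frequencies $\rho$ and $\rho'$. There are finitely many frequencies. For large $j$, property (i) therefore forces $\rho=\rho'>0$, and then $a'-a$ is bounded. The finite bars of bounded degree have bounded length by (i), and if such a bar contains a large $t$, then $\rho=\rho'=0$. This proves 2).

It also proves 1), because the local ranks and the number of critical values in a unit interval are bounded. Part 3) follows in the same way from (ii). $\square$

\section{The type numbers}

\begin{theorem}
Let $n\geq3$, and let the class $[h]$ be finite for a Finsler metric on $S^n/\Gamma$. If $n$ is even and $\Gamma\neq1$, assume that $h\neq1$. Then there is an integer $e\geq0$ such that
$$
\mu_j=b_j+e\qquad\text{for all sufficiently large } j .
$$
\end{theorem}

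{\sc Proof.} Let $p\equiv1$ modulo $2|\Gamma|$ be a prime such that $p>2\kappa+4$ and the slice groups have no $p$-torsion. All large primes in this progression qualify. The frequency $\rho_*$ of Lemma 2 for $\K=\F_p$ may depend on $p$. We keep an infinite set of these primes for which it is the same. In steps 1)--3) the prime is fixed and the coefficients are $\F_p$.

1) {\it A family of complexes of bounded rank.} Let $\cC(Y)$ be the cochain complex of the homotopy quotient of an $S^1$-space $Y$. A cocycle representing $u$ makes it a differential graded $R$-module. By the Gysin sequence, the cone of $u$ on $\cC(Y)$ computes $H^*(Y)$.

Resolve each summand of $A$ in Theorem 1 by free $R$-modules, and let $L$ be the sum of these resolutions. Choose a quasi-isomorphism $L\to\cC(\Lambda)$. Let $L_J\subset L$ be the part corresponding to
$$
A_{\leq J}=R\oplus\bigoplus_{j\leq J}A_j .
$$
Put
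$$
\cN(t,J)=\mathrm{Cone}\,\big(L_J\to\cC(\Lambda^t)\big),\qquad J(t)=[\rho_*t/\nu],\qquad \cN(t)=\cN(t,J(t)).
$$

We call a basis class of $H^*(\Lambda)$ {\it low} if its weight is at most $J(t)$, and {\it born} if its restriction to $\Lambda^t$ is not zero. Let $r_t$ be the restriction map from the span of the low classes to $H^*(\Lambda^t)$. The basis classes have distinct degrees, so $\rk r_t$ is the number of classes which are both low and born.

The cohomology of the cone of $u$ on $\cN(t)$ is $\coker r_t\oplus\ker r_t[1]$. Denote its Poincar\'e polynomial by $B_t(z)$ and its dimension by $\lambda(t)$. The $R$-module $H^*(\cN(t))$ is finitely generated, and $\lambda(t)$ is its rank plus twice the number of its cyclic torsion summands. Hence
\begin{equation}
\label{rank}
\rk H^*(\cN(t))\leq\lambda(t).
\end{equation}
In the case of equality the module is free, with Poincar\'e series $B_t(z)/(1-z^2)$.

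By Lemma 2, for large $t$, a class which is low or born, but not both, has weight within $\kappa+1$ of $J(t)$. By the same lemma $\lambda(t)$ is bounded. Moreover, for large $t$, all exponents of $B_t$ lie within a constant distance of the numbers $\rho t$, where $\rho$ runs over the frequencies. This last constant does not depend on $p$.

2) {\it For large $t$ we have}
\begin{equation}
\label{smith}
\lambda(t)\leq\rk H^*(\cN(pt)).
\end{equation}

Let $l$ be the number of low classes at level $t$, and put $\beta=\dim H^*(\Lambda^t)$. Then $\lambda(t)=l+\beta-2\,\rk r_t$.

Since $[J(pt)/p]=J(t)$, the free part of $A_{\leq J(pt)}$ is generated by $1$ and by the generators of $A_{pj}$, where $j\in\J$ and $j\leq J(t)$. So it has rank $l$. By (\ref{phi}), the right-hand side of (\ref{smith}) equals $l+\beta-2\,\rk\Phi_t$, where $\Phi_t$ is the composition
$$
A_{\leq J(pt)}\stackrel{\Phi}{\longrightarrow}H^*(\Lambda)\otimes R\longrightarrow H^*(\Lambda^t)\otimes R .
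$$
We must show that $\rk\Phi_t\leq\rk r_t$.

The submodule $A_{\leq J(pt)}$ is generated by the elements of degree at most $J(pt)\nu+1$, so it is $\Psi$-invariant. Split it, and $H^*(\Lambda)\otimes R$, into blocks according to the parity of the degree and the generalized eigenvalue of $\Psi$. The map $\Phi$ respects the blocks. Two basis classes of $H^*(\Lambda)$ lie in the same block when they have the same parity and their weights agree modulo $p-1$.

The module $A/uA$ embeds into $H^*(\Lambda)$, and $k^{pj}=k^j$. Hence the rank of a block of $A_{\leq J(pt)}$ is the number of low classes in the corresponding block of $H^*(\Lambda)$. The rank of its image under $\Phi_t$ is at most this number, and it is also at most the number of born classes in the block.

As $p>2\kappa+4$, each block contains at most one class which is low or born but not both. So the smaller of the two numbers is the number of classes in the block which are both low and born. Summing over the blocks, we obtain (\ref{smith}).

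3) {\it Long intervals on which $H^*(\cN(t))$ is free.} Let $\Sigma$ consist of the positive multiples of $\nu/\rho_*$ and of the lengths of our prime geodesics. Then $p\Sigma\subset\Sigma$, and $\lambda$ is locally constant outside $\Sigma$. Let $\lambda_\infty$ be the upper limit of $\lambda(t)$ as $t\to\infty$, $t\notin\Sigma$. Choose an open interval $I$, far from the origin and disjoint from $\Sigma$, on which $\lambda=\lambda_\infty$. By (\ref{rank}) and (\ref{smith}), for $i\geq1$ and $t\in p^iI\setminus\Sigma$ we have
$$
\lambda_\infty\leq\lambda(t/p)\leq\rk H^*(\cN(t))\leq\lambda(t)\leq\lambda_\infty .
$$
So $H^*(\cN(t))$ is free for these $t$.

The set $\Sigma$ is a finite union of arithmetic progressions and does not depend on $p$. Every sufficiently long interval therefore contains a gap of $\Sigma$ of length greater than some fixed $\eta>0$. Apply this to $p^{i-1}I$. We obtain intervals $[T,T']\subset p^iI$ of length $p\eta$, with $T$ arbitrarily large, which are disjoint from $p\Sigma$. We may assume that $T,T'\notin\Sigma$.

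Let $s\in\Sigma\cap[T,T']$, and let $t_-<s<t_+$ be close to $s$. Put $\cN_\pm=\cN(t_\pm)$ and $\cN_0=\cN(t_+,J(t_-))$, and let
$$
W_s=H^*_{S^1}(\Lambda^{t_+},\Lambda^{t_-}),\qquad G_s=A_{\leq J(t_+)}/A_{\leq J(t_-)} .
$$
Since $s\notin p\Sigma$, the geodesics of length $s$ have multiplicities prime to $p$, and $G_s$ is zero or equals $A_j$ with $p\nmid j$. So both modules are finite-dimensional, and $W_s$ has the same Poincar\'e polynomial as its rational counterpart. There are exact sequences
$$
W_s^j\to H^j(\cN_0)\to H^j(\cN_-)\to W_s^{j+1},\qquad
G_s^j\to H^j(\cN_0)\to H^j(\cN_+)\to G_s^{j+1}.
$$
The modules $H^*(\cN_\pm)$ are free. Hence the images of $W_s$ and of $G_s$ both equal the torsion submodule of $H^*(\cN_0)$. Taking Poincar\'e series $P$ and subtracting, we get
$$
P(W_s)-P(G_s)=z\big(P(H^*\cN_-)-P(H^*\cN_+)\big).
$$
Summation over $s$ gives
\begin{equation}
\label{main}
(1-z^2)\sum_{s\in\Sigma\cap[T,T']}\big(P(W_s)-P(G_s)\big)=z\big(B_T(z)-B_{T'}(z)\big).
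\end{equation}

4) {\it End of the proof.} For a frequency $\rho>0$ let $\mu_j^\rho$ be the contribution to $\mu_j$ of the geodesics of frequency $\rho$. Put $a_j^\rho=\mu_j^\rho-g_j$ if $\rho=\rho_*$, and $a_j^\rho=\mu_j^\rho$ otherwise.

For large $T$, the ranges of degrees in (\ref{main}) which belong to different frequencies are far apart. Comparing coefficients, we obtain
\begin{equation}
\label{two}
a_{j+2}^\rho=a_j^\rho\qquad\text{for }\ \rho T+\kappa'<j<\rho T'-\kappa',
\end{equation}
where $\kappa'$ does not depend on $p$. The sequence $a_j^\rho$ does not depend on $p$ either. Letting $p$ grow, we see that (\ref{two}) holds on arbitrarily long ranges of $j$.

Fix $j>\kappa+1$. Apply Lemma 1 to the prime geodesics of frequency $\rho$, with $d_0=2\nu$ and with $m_0$ large. Only the iterates $c_i^{k_i+m}$, $1\le m\le m_0$, contribute to the degrees $j+d$ and $j+d+2$. Such an iterate has the homotopy class of $c_i^m$, and its local groups are those of $c_i^m$ shifted by $d$. Hence
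$$
a^\rho_{j+d}=a^\rho_j,\qquad a^\rho_{j+d+2}=a^\rho_{j+2}
$$
for a set of $d$ with bounded gaps. For one of these $d$ the degree $j+d$ lies in a range where (\ref{two}) holds. So $a_{j+2}^\rho=a_j^\rho$.

Geodesics of frequency zero do not contribute to degrees above $\kappa$. Summing over $\rho$ and using (\ref{betti}), we find that $\mu_j-b_j$ has period $2$ for large $j$. By (\ref{morse}), the difference of its two values is $\pm(Q_{j+1}-Q_{j-1})$ for all large $j$. The numbers $Q_j$ lie between $0$ and $\mu_j$, so they are bounded. Hence the two values coincide. $\square$

\section{Closed geodesics}

We need a fact about finite groups which belongs to the theory of the Artin exponent \cite{Lam}.

\begin{lemma}
For every finite non-cyclic group $G$ there are $g\in G$ and a prime $\ell$ with the following property. If a representation of $G$ is induced from a rational representation of a cyclic subgroup, then the trace of $g$ on it is divisible by $\ell$.
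\end{lemma}

{\sc Proof.} By Mackey's formula we may replace $G$ by a minimal non-cyclic subgroup. All proper subgroups of $G$ are then abelian, so $G$ is solvable. Thus it has a normal subgroup of prime index $\ell$, and this subgroup is cyclic. Let $g$ generate it. No other cyclic subgroup contains a conjugate of $g$. So the trace is zero unless we induce from $\langle g\rangle$. In that case it equals $\ell\chi(g)$, since a rational character $\chi$ takes the same integer value on all generators of a cyclic group. $\square$

Let $[h]$ be finite, and let $V_j$ be the sum of the local rational equivariant cohomology groups of degree $j$ of the critical circles in $X$. The group $C(h)$ acts on $V_j$. The stabilizer of a critical circle acts freely, by translations, on a closed geodesic of $S^n$. So it is cyclic, and $V_j$ is a sum of representations of the kind considered in Lemma 3.

\begin{theorem}
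Let $M=S^n/\Gamma$, $n\geq4$, be endowed with a Finsler metric, and let $h\in\Gamma$. Assume that one of the following holds:

1) the metric is reversible, and $h$ is conjugate to $h^{-1}$;

2) the centralizer $C(h)$ is not cyclic.

\noindent Then the class $[h]$ contains infinitely many geometrically distinct closed geodesics.
\end{theorem}

{\sc Proof.} Suppose that $[h]$ is finite. If $n$ is even and $h=1$, we pass to $S^n$, so that Theorem 3 applies. Since $N\geq4$, formula (\ref{betti}) gives arbitrarily large $j$ with $b_j=1$ and $b_{j+1}=0$. For such $j$ we have
\begin{equation}
\label{one}
\mu_j-\mu_{j+1}=1 .
\end{equation}

1) Reversal acts on the set of closed geodesics of class $[h]$. It has no fixed points and preserves the local ranks. Hence all $\mu_j$ are even, which contradicts (\ref{one}).

2) Here $n$ is odd. For a subgroup $K\subset C(h)$ consider the covering $S^n/\langle K,h\rangle$ of $M$. The class of $h$ in it is finite, and its Betti numbers $b_j$ are the same as for $M$. Its type numbers are $\dim V_j^K$, because $h$ acts on $X$ as a shift and so acts trivially on $V_j$. By (\ref{one}), for a suitable $j$,
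$$
\dim V_j^K-\dim V_{j+1}^K=1\qquad\text{for all }K\subset C(h).
$$
A rational character is determined by its averages over cyclic subgroups. So the character of $V_j-V_{j+1}$ is identically $1$. This contradicts Lemma 3. $\square$

Some assumption on $h$ is necessary. If the eigenvalues of $h$ are distinct, then the class $[h]$ in a round lens space is finite.

For $n=3$ all $b_j$ with $j>0$ are even, and the above argument fails. For the total number of closed geodesics the gap can be closed by using the prime $2$.

\begin{theorem}
A compact space form $S^n/\Gamma$, $n\geq2$, carries a Finsler metric with finitely many prime closed geodesics if and only if $\Gamma$ is cyclic.
\end{theorem}

{\sc Proof.} A cyclic $\Gamma$ lies in $\{\pm1\}$ or in a maximal torus of $SO(n+1)$. So it preserves a Katok metric \cite{Katok,Ziller}. If $\Gamma$ is not cyclic, then $n$ is odd, and for $n\geq5$ we apply Theorem 4 with $h=1$.

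Let $n=3$, let $\Gamma$ be non-cyclic, and suppose that there are finitely many prime closed geodesics. The order of $\Gamma$ is even \cite{Wolf}, so $-1\in\Gamma$. Lift the metric to $\R P^3$, and let $\Lambda_+$ and $\Lambda_-$ be the spaces of contractible and of non-contractible curves in it. Let $o(t)$ be the total dimension of the odd part of $H^*_{S^1}(\Lambda_-^t;\Q)$. For a function $f$ put $\bar f(T)=T^{-1}\int_0^Tf\,dt$. We prove two incompatible statements.

1) {\it $\liminf\bar o(T)=0$.}

Take $\K=\F_2$. Since $\R P^3$ is a group, both spaces $\Lambda_\pm$ are homotopy equivalent to $\R P^3\times\Omega S^3$. Their Poincar\'e series is $(1+z)(1+z^2)/(1-z^2)$. By Lemma 2 the functions
$$
f_\pm(t)=\dim H^*(\Lambda_\pm^t)-2\rho_*t
$$
are bounded. The number $\rho_*$ is the same for both signs, by Theorem 2.

The fixed set of $\Z_2\subset S^1$ in $\Lambda_+^{2t}$ is $\Lambda_+^t\sqcup\Lambda_-^t$. The Smith inequality gives $f_-(t)\leq f_+(2t)-f_+(t)$. So $\bar f_-(T)\leq\bar f_+(2T)-\bar f_+(T)$. As $\bar f_+$ is bounded, it follows that
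\begin{equation}
\label{mean}
\liminf\bar f_-(T)\leq0 .
\end{equation}

We have $\Lambda_-=X/\{\pm1\}$, where $-1$ acts as the element of order two of the circle $\R/2\Z$. Hence the integral class $u$ is divisible by $2$ in the equivariant cohomology of $\Lambda_-$. By the Leray--Hirsch theorem,
$$
H^*(\Lambda_-^t)=H^*_{S^1}(\Lambda_-^t)\otimes H^*(S^1),
$$
naturally in $t$. In particular $H^*_{S^1}(\Lambda_-)$ lies in even degrees. Let $o_2(t)$ be the dimension of the odd part of $H^*_{S^1}(\Lambda_-^t;\F_2)$. It counts finite bars only, so it is bounded, and $o_2\geq o$. We obtain
$$
f_-(t)=2(\chi(t)-\rho_*t)+4o_2(t),
$$
where $\chi(t)$ is the Euler characteristic of $H^*_{S^1}(\Lambda_-^t)$. It is the same over $\F_2$ and over $\Q$.

The function $\chi(t)$ is the sum of the local Euler characteristics of the iterates $c^m$ of length less than $t$, where $c$ is prime and non-contractible and $m$ is odd. For each $c$ the summand depends only on $\gcd(m,D)$. Extended by zero to even $m$, it is an even periodic function on $\Z$ which vanishes at $0$. Therefore, away from the critical values, $\chi(t)$ is a linear function plus finitely many odd periodic functions. The linear function is $\rho_*t$, since $\chi(t)-\rho_*t$ is bounded. So the mean of $\chi(t)-\rho_*t$ tends to zero, and (\ref{mean}) proves 1).

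2) {\it $\liminf\bar o(T)>0$.}

We use a theorem of Bangert and Klingenberg \cite[Theorem 3]{BK}, whose proof does not use reversibility. Suppose that a closed geodesic has non-zero local homology, that all its iterates have index zero, and that it is not shortest in its free homotopy class. Then there are infinitely many closed geodesics.

In our situation it follows that geodesics with $\mi=0$ have no local homology. Indeed, otherwise we could apply this theorem to a long iterate. So all the representations $V_j$ of $\Gamma=C(-1)$ are finite-dimensional.

Relations (\ref{morse}) hold for representations of $\Gamma$. The group acts trivially on $H^*_{S^1}(X;\Q)$, and $b_0=1$, $b_2=b_4=\dots=2$. Take $g$ and $\ell$ from Lemma 3. The alternating sum of (\ref{morse}) over $j\leq2i+1$ gives
$$
\mathrm{tr}\,(g\,|\,Q_{2i+1})\equiv2i+1\pmod\ell .
$$
So there is a finite bar of degree $2i+1$ whenever $\ell\nmid2i+1$. It starts at a level $O(i)$, and a bounded number of bars start at each level. Hence, for some $c>0$ and all large $T$, at least $cT$ critical values below $T$ are starting points of odd bars.

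Each bar reaches at least the next critical value. The critical values lie in finitely many progressions $S(c_i)\Z$. Two such progressions are either commensurable or equidistributed with respect to each other. So, for small $\eta>0$ and large $T$, fewer than $cT/2$ critical values below $T$ are followed by another one within distance $\eta$. Thus $\int_0^{T+\eta}o\,dt\geq c\eta T/2$. This proves 2) and the theorem. $\square$

We turn to bumpy metrics.

\begin{lemma}
Let the metric be bumpy, let $c$ be prime with $\mi>0$, and let $\mathcal P$ be an infinite arithmetic progression of positive integers. Suppose that the number of $m\in\mathcal P$ with $\ind c^m=j$ is periodic in $j$ for large $j$. Then $\ind c^m=m\mi$ for all $m\in\mathcal P$.
\end{lemma}

{\sc Proof.} Comparing densities, we see that $\mi$ is rational. Let $\vartheta$ be the point of a torus whose coordinates are the numbers $\theta$ in (\ref{bott}), and let $G$ be the closure of $\Z\vartheta$. Then
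$$
\ind c^m-m\mi=\varphi(m\vartheta),\qquad \varphi(x)=\sum s_\theta\psi(x_\theta).
$$
Outside the walls $\{x_\theta=0\}$ the function $\varphi$ is locally affine on $G$. On a dense set its values lie in a discrete set, so it is locally constant there. Its mean over each component of $G$ is zero, because the $\theta$ are irrational.

Suppose that $\varphi(m_0\vartheta)\neq0$ for some $m_0\in\mathcal P$. Then $\varphi$ jumps across a piece of a wall in the component of $m_0\vartheta$. A wall is a closed subgroup of $G$, so along this piece each coordinate is either non-constant or equal to a rational constant. Hence the piece contains a point $x$ such that no point $x+l\vartheta$, $l\in\Z\setminus\{0\}$, lies on a wall.

Choose large $m,m'\in\mathcal P$ such that $m\vartheta$ and $m'\vartheta$ are very close to $x$, the values $\varphi(m\vartheta)$ and $\varphi(m'\vartheta)$ are different, and $d=(m'-m)\mi$ is a multiple of the period. Then $\ind c^{m'+l}=d+\ind c^{m+l}$ for all $l\neq0$ in any prescribed bounded range, but not for $l=0$. So the value $\ind c^m$ is taken once more than the value $d+\ind c^m$. This contradicts the periodicity. $\square$

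\begin{theorem}
Let $M$ be an orientable space form of dimension $n\geq3$ with a bumpy Finsler metric. Then either $M$ has at least $2[(n+1)/2]$ prime closed geodesics, or it has at least two of even index and at least two of odd index. In particular, it has at least four prime closed geodesics.
\end{theorem}

{\sc Proof.} Assume that there are finitely many, and take $h=1$, so that $N=n$. An iterate $c^m$ of a prime geodesic contributes $1$ to the type number of degree $\ind c^m$ if it is contractible and $\ind c^m-\ind c$ is even. Otherwise it contributes nothing. The contributing $m$, if there are any, are all the multiples or all the odd multiples of some integer. All mean indices are positive, since otherwise $\mu_0=\infty$ and $\mu_1<\infty$, which contradicts (\ref{morse}).

Call a degree {\it good} if it has the parity of $n-1$, and {\it bad} otherwise. By (\ref{betti}), $b_j=0$ for bad $j$. Let $r_+$ and $r_-$ be the numbers of contributing prime geodesics of good and of bad index. By Theorem 3, $\mu_j=b_j+e$ for large $j$. Since $b_j=2$ for infinitely many good $j$, Lemma 4 shows that $r_+\geq2$. If $r_-\geq2$, we are done.

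Let $r_-\leq1$. If $r_-=1$, then by Lemma 4 the contributing iterates of this geodesic have indices $2,4,6,\dots$ or $1,3,5,\dots$. So in either case $e=r_-$, we have $\mu_j=e$ for all bad $j\geq1$, and $\mu_0=0$ if $n$ is even.

We now count as in \cite{DLW}. Fix a large bad degree $j_0$. Apply Lemma 1 to all prime geodesics, with $d_0=2(n-1)$ and with $m_0$ and $d$ large. Let $Z_j$ be the number of contributing iterates $c_i^{k_i}$ of index $d+j$. Then
$$
\mu_d=Z_0+2\mu_0,\qquad \mu_{d\pm j}=Z_{\pm j}+\mu_j\quad(0<j<j_0).
$$
For good $j$ with $0<j<j_0$ put $\delta_j=b_{d\pm j}-b_j$. By (\ref{betti}), this is $1$ for $j\leq n-1$ and $0$ otherwise. Using (\ref{morse}) and the equality $Q_{j+1}+Q_j=\mu_{j+1}=e$, we get
$$
Z_{\pm j}=\delta_j+e-Q_j-Q_{j-1}=\delta_j+Q_{j+1}-Q_{j-1}.
$$
The sum of the $Z_j$ over good $j$ is at most $r_+$.

If $n$ is even, then $Q_0=\mu_0=0$. Summation gives $r_+\geq n+2Q_{j_0}\geq n$.

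If $n$ is odd, then $Q_1=e-\mu_0$ and $Z_0=2+e-2\mu_0$. Hence
$$
r_+\geq Z_0+(n-1)-2Q_1=n+1-e,
$$
and so $r_++r_-\geq n+1$. $\square$

{\sc Remark.} By Katok's examples, the bound of four is sharp for $S^3$, for three-dimensional lens spaces and for $S^4$. For $n\geq5$, Theorem 6 reduces the bumpy case of Anosov's conjecture to metrics with at least two prime closed geodesics of each index parity. We have not been able to settle that case.

\end{document}
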